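\documentclass[12pt]{article}
\usepackage{amssymb,latexsym,amsmath}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\N{\mathbb N}
\DeclareMathOperator{\im}{Im}
\newcommand{\qed}{\hfill$\Box$\vspace{.1in}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{con}{Conjecture}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{prop}{Proposition}[section]

\begin{document}

\title{Proof of a conjecture of \\ Hellerstein, Shen and Williamson}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ be a real transcendental meromorphic function, not entire, with simple poles. It is shown that if $f$ and $f''$ have only real zeros and poles, then $f$ is $\tan z$ or $z \cot z$, up to real re-scaling, translation and the addition of a linear function. This proves a conjecture of Hellerstein, Shen and Williamson. For functions with infinitely many poles, a complete classification is also obtained when the hypotheses are allowed finitely many exceptions. \\
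Keywords: meromorphic function, non-real zeros, level curves.
MSC 2020: 30D30, 30D35.
\end{abstract}

\section{Introduction}

A meromorphic function in the plane is said to be real if its values on $\R$ are real or infinite. The subject of this paper is the determination of those real meromorphic $f$ for which the zeros and poles of $f$ and $f''$ all lie on $\R$. For entire $f$ the answer is the Laguerre-P\'olya class: this was Wiman's conjecture, settled by the combined work of Levin and Ostrovskii \cite{LeO}, Sheil-Small \cite{SS}, and Bergweiler, Eremenko and Langley \cite{BEL}. For functions with poles, Hellerstein, Shen and Williamson proposed the following in 1984.

\begin{con}[\cite{HSW}]\label{conhsw}
Suppose that $f$ is real, transcendental and meromorphic in the plane, that $f$ has at least one pole but no multiple poles, and that none of $f$, $f'$, $f''$ has a non-real zero or pole. Then $f(z) = C \tan (az+b) + Dz + E$ with real constants $a, b, C, D, E$.
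\end{con}

Earlier work has confirmed the conjecture in several cases, among them the following:\\
(a) $f'$ omits a finite value (see \cite{HSW,HinRos,La09,Nicks} and the references in \cite{La22});\\
(b) $f''/f'$ has finitely many zeros and $f$ has infinitely many poles \cite[Theorem 1.5]{La14};\\
(c) $f$ maps the upper half-plane into itself \cite[Theorem 1.4]{La14} or, more generally, has infinitely many zeros and poles, which are simple and interlaced \cite{La21};\\
(d) $f''/f$ has no zeros, by the main theorem of Langley's paper \cite{La22}.

The first theorem gives the full conjecture, and needs no assumption on $f'$.

\begin{thm}\label{thm1}
Let $f$ be a real transcendental meromorphic function in the plane, with at least one pole and no multiple poles, such that $f$ and $f''$ have only real zeros and poles. Then there exist $a, b, C, D, E \in \R$, with $aC \neq 0$, such that one of the following holds:\\
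(i) $f(z) = C \tan (az+b) + Dz + E$;\\
(ii) $f(z) = C (az+b) \cot (az+b) + Dz + E$.\\
In case (ii), $f'$ has infinitely many non-real zeros. In particular, Conjecture \ref{conhsw} is true.
\end{thm}

The example $z \cot z$ was noticed in \cite{La21}. Theorem \ref{thm1} will be deduced from two further results, which treat infinitely many and finitely many poles respectively.

\begin{thm}\label{thm2}
For a real meromorphic function $f$ in the plane the following are equivalent.\\
(i) $f$ has infinitely many poles, all but finitely many of them simple, and $f$ and $f''$ have finitely many non-real zeros and poles.\\
(ii) $f$ has the form
\begin{equation}\label{form}
f = A + iB \, \frac{\Theta + 1}{\Theta - 1}, \quad \Theta (z) = R(z) e^{icz},
\end{equation}
where $A$ and $B \not\equiv 0$ are real polynomials of degree at most $1$, $c > 0$, and $R$ is a rational function with $|R| = 1$ on $\R$.

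If these conditions hold and $f'$ has finitely many non-real zeros, then $B$ is constant.
\end{thm}

The closest earlier result is in \cite{La21}, where the form (\ref{form}), with $B$ constant, was obtained when the zeros and poles of $f$ are real, simple and interlaced. The next theorem allows arbitrary multiplicities.

\begin{thm}\label{thm3}
Let $f$ be a real meromorphic function in the plane whose set of poles is finite and non-empty. Then $f$ and $f''$ have only real zeros and poles if and only if
\begin{equation}\label{ratform}
f(z) = (z-p) \, Q \left( \frac1{z-p} \right),
\end{equation}
where $p \in \R$ and $Q$ is a real polynomial of degree at least $2$ with only real zeros.
\end{thm}

The functions (\ref{ratform}) occur in Hinkkanen's classification \cite{Hin1,Hin2} of meromorphic functions all of whose derivatives have only real zeros, and they include the rational functions with poles found in \cite{La22}. The case of infinitely many multiple poles is not treated here. It contains further examples, such as $(2 + \tan z)^2$ (see \cite{La14}); the fact that it cannot arise under the hypotheses of \cite{La22} is proved there and does not follow from the present results.

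The proofs have two main steps. The first bounds the growth of $f'/f$ by applying Julia's lemma to inverse branches of the Newton function $z - f/f'$. This function was used by Sheil-Small \cite{SS}, iteration has been applied to such problems in \cite{Hin2,La22}, and the domains on which the branches are taken come from \cite{La21}. The second step rests on the observation that $\im (f - zf')$ is strictly monotone along each curve in the upper half-plane on which $f'$ is real. This makes it possible to assign to each large zero of $f''$ its own pole of $f$. The observation was suggested by Klein's relation for the real inflection points of algebraic curves \cite{Klein}, and the system of curves resembles the nets of Eremenko and Gabrielov \cite{EG}. The half-plane methods of Levin and Ostrovskii \cite{GO,LeO} are used throughout.

\section{Preliminaries and examples}\label{examples}

Write $z = x+iy$ and $\widetilde u (z) = \overline{u( \bar z)}$, and for $r \geq 1$ set
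$$
H = \{ z \in \C : y > 0 \}, \quad \Omega_r = \{ z \in H : |z| > r \}, \quad \kappa (z) = \frac{|z|^2}{y} .
$$
Closures and boundaries are taken in $\C$ unless otherwise stated. A function is bounded near infinity on a set if it is bounded on the part of that set outside some disc. A zero-free function has bounded argument if a continuous branch of its argument is bounded.

Every function in (i) or (ii) of Theorem \ref{thm1} has real simple poles and a second derivative with only real zeros. This follows from
$$
(\tan z)'' = \frac{2 \sin z}{\cos^3 z}, \quad (z \cot z)'' = \frac{2z^2}{\sin^3 z} \left( \frac{\sin z}{z} \right)' ,
$$
since $z^{-1} \sin z$ belongs to the Laguerre-P\'olya class. Whether the zeros of $f$ itself are real depends on the constants, but they are when $D = E = 0$. Thus both cases occur.

If $f$ is given by (\ref{ratform}) then $f''(z) = (z-p)^{-3} Q''(1/(z-p))$, so the sufficiency in Theorem \ref{thm3} follows from Rolle's theorem.

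\subsection{The functions (\ref{form})}\label{formsection}

Let $f$ be as in (\ref{form}) and set
$$
\ell = A - iB, \quad K = i \, \frac{\Theta + 1}{\Theta - 1}, \quad \omega = \frac{\Theta'}{2i \Theta}, \quad q = \frac{2B' \omega + B \omega'}{2B \omega^2} .
$$
Then $K$ is real meromorphic, while $\omega$ and $q$ are real rational functions with $\omega (\infty) = c/2$ and $q(\infty) = 0$. The identities $1 + K^2 = -4 \Theta (1 - \Theta)^{-2}$ and $K' = - \omega (1+K^2)$ lead to
\begin{eqnarray}
f - \ell &=& B (K+i), \label{f0} \\
f' - \ell' &=& \frac{4 \Theta}{(1 - \Theta)^2} \left( B \omega + \frac{B' (1 - \Theta)}{2i} \right), \label{f1} \\
f'' &=& 2B \omega^2 (1+K^2)(K - q). \label{f2}
\end{eqnarray}

\begin{lem}\label{lemform}
The function (\ref{form}) satisfies condition (i) of Theorem \ref{thm2}. Moreover, $|\Theta| < 1$ on $\Omega_r$ for large $r$, and
\begin{equation}\label{f1asym}
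f' - \ell' = (2c + o(1)) \frac{B \Theta}{(1 - \Theta)^2} \quad \hbox{as $z \to \infty$ in $\overline H$.}
\end{equation}
If $B$ is non-constant then $f'$ has infinitely many non-real zeros.
\end{lem}
\textit{Proof.} Similar calculations appear in \cite[Section 2]{La14}. Expanding $\log R$ in powers of $1/z$ gives $\log |\Theta (z)| = -cy + O(|y| |z|^{-2})$ as $z \to \infty$. Hence $|\Theta| < 1$ on $\Omega_r$ for large $r$, and (\ref{f1asym}) follows from (\ref{f1}). Also, all large solutions of $\Theta = 1$ are real. They are simple and infinite in number, because $\omega (\infty) \neq 0$. For a real rational function $s$, the same reasoning applied to $\Theta (s-i)/(s+i)$ shows that all large solutions of $K = s$ are real. Taking $s = -A/B$ and $s = q$ establishes condition (i).

Now let $B$ be non-constant, so that $\ell' \neq 0$. By (\ref{f1asym}), $f'$ has finitely many real zeros. By (\ref{f1}), the function $G = (1 - \Theta)^2 f'$ has finitely many poles and order at most $1$, tends to $\ell'$ on the positive imaginary axis, and grows exponentially on the negative imaginary axis. It is therefore not a rational multiple of any $e^{\alpha z}$, and so has infinitely many zeros. All but finitely many of these are zeros of $f'$, since $G = 4B \omega$ where $\Theta = 1$.
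\qed

\section{Lemmas needed for the proofs}

Denote by $\mathfrak{T}(r,u) = \mathfrak{m}(r,u) + \mathfrak{N}(r,u)$ the Tsuji characteristic of $u$ in $H$ \cite{BEL,GO}. Here
\begin{equation}\label{tsujim}
\mathfrak{m}(r,u) = \frac1{2 \pi} \int_{\arcsin (1/r)}^{\pi - \arcsin (1/r)} \log^+ |u(r e^{i \theta} \sin \theta )| \, \frac{d \theta}{r \sin^2 \theta} ,
\end{equation}
the term $\mathfrak{N}(r,u)$ is bounded if $u$ has finitely many poles in $H$, and $\mathfrak{T}(r,1/u) = \mathfrak{T}(r,u) + O(1)$. The following known results will be used, all functions in them being meromorphic in the plane.

\begin{lem}\label{lemknown}
(i) {\rm (\cite{BEL}; \cite[Lemma 2.1]{La14})} If $f$ and $f''$ have finitely many non-real zeros and poles, then $\mathfrak{T}(r, f'/f) = O(\log r)$ as $r \to \infty$.\\
(ii) {\rm (Langley; see \cite[Lemma 3.1]{La21}, \cite[Lemma 3.3]{La22})} If $L \not\equiv 0$ is real, has finitely many non-real poles and satisfies $\mathfrak{T}(r,L) = O(\log r)$, then only finitely many $\alpha \in \C$ are limits of $z - 1/L(z)$ along paths tending to infinity in $\C \setminus \R$.\\
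(iii) {\rm (\cite{LeO}; \cite[Lemma 2.2]{La14})} If $S$ is real and $\mathfrak{T}(r,S) = O(\log r)$, then the Nevanlinna proximity function satisfies
\begin{equation}\label{LO}
\int_r^\infty \frac{m(t,S)}{t^3} \, dt = O \left( \frac{\log r}{r} \right) \quad \hbox{as $r \to \infty$.}
\end{equation}
\end{lem}

\begin{lem}\label{lemjulia}
Let $\Phi : H \to H$ be analytic and let $\lambda = \inf_{w \in H} \im \Phi (w) / \im w$.\\
(i) $\Phi (w)/w \to \lambda$ as $w \to \infty$ non-tangentially.\\
(ii) If $|\Phi (w_n)| \sim |w_n|$ and $\im \Phi (w_n) \sim \im w_n$ for some sequence $w_n \to \infty$ in $H$, then $\lambda = 1$.\\
(iii) If $\lambda < 1$ and $\Phi$ has no fixpoint in $H$, then there exist $\tau \in \R$ and $\mu \in (0,1]$ such that $(\Phi (w) - \tau)/(w - \tau) \to \mu$ as $w \to \tau$ non-tangentially, and
$$
\frac{\im \Phi (w)}{|\Phi (w) - \tau|^2} \geq \frac1\mu \cdot \frac{\im w}{|w - \tau|^2} \quad (w \in H).
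$$
\end{lem}
\textit{Proof.} Parts (i) and (iii) are the theorems of Julia, Carath\'eodory and Wolff \cite[Chapters 4 and 5]{Sha}. In (ii) it is clear that $\lambda \leq 1$, and $\lambda \geq 1$ follows on letting $n \to \infty$ in the Schwarz-Pick inequality
$$
\frac{|\Phi (w) - \Phi (w_n)|^2}{\im \Phi (w) \im \Phi (w_n)} \leq \frac{|w - w_n|^2}{\im w \im w_n} .
$$
\qed

\subsection{Functions of moderate growth}

\begin{definition}
A function $u$ will be called moderate if there exist $M, r \geq 1$ and $N \in \N$ such that $|u| \leq M \kappa^N$ on $\Omega_r$.
\end{definition}

Rational functions and $1/y$ are moderate, as are sums and products of moderate functions. For $z \in \Omega_{2r}$, the open disc $\Delta_z$ of centre $z$ and radius $y/2$ lies in $\Omega_r$, and $\kappa \leq 5 \kappa (z)$ on $\Delta_z$.

\begin{lem}\label{lemmod1}
Let $u$ be analytic on $\Omega_r$.\\
(i) If $u$ is moderate then so is $u'$.\\
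(ii) If $u$ has no zeros and $u'/u$ is moderate, then $\log |u|$ is moderate.\\
(iii) If $u$ has no zeros, and either $y u'/u$ is bounded or $u$ has bounded argument, then $u$ and $1/u$ are moderate.
\end{lem}
\textit{Proof.} Part (i) is Cauchy's estimate on $\Delta_z$. For (ii) and (iii), integrate $u'/u$ from a fixed point up the imaginary axis to $i|z|$, and then along a circle centred at $0$ to $z$. This path has length $O(|z|)$, on it $\kappa \leq \kappa (z)$, and the integral of $|d \zeta| / \im \zeta$ along it is at most $\log \kappa (z) + O(1)$. It remains to note that if $\arg u$ is bounded then $|u'/u| = |\nabla \arg u| = O(1/y)$ on $\Omega_{2r}$, by the gradient estimate for harmonic functions on $\Delta_z$.
\qed

\begin{lem}\label{lemmod2}
(i) A moderate real meromorphic function in the plane with finitely many poles is rational.\\
(ii) Let $u$ be moderate. There is no infinite sequence of non-constant continuous subharmonic functions $v_n \geq 0$ in the plane such that the sets $\{ v_n > 0 \}$ are pairwise disjoint subsets of $H$, and $v_n \leq |u|$ on some $\Omega_r$.\\
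(iii) If $S$ is real meromorphic in the plane and $1/S$ is moderate, then (\ref{LO}) holds.
\end{lem}
\textit{Proof.} Suppose that $v \geq 0$ is continuous and subharmonic for large $|z|$, with $v(z) \leq M (|z|^2/|y|)^N$. It will be shown that $v(z) = O(|z|^N)$. Let $|z_0| = 2 \rho$ be large, let $z_1$ maximise $(\rho - |z - z_0|)^N v(z)$ on $|z - z_0| \leq \rho$, and put $d = \rho - |z_1 - z_0|$. It may be assumed that $d > 0$. On the disc $|z - z_1| < d/2$ the function $v$ is at most $2^N v(z_1)$, and the strip $|y| < \varepsilon d$ covers a proportion less than $3 \varepsilon$ of this disc. The sub-mean value inequality therefore gives
$$
v(z_1) \leq 3 \varepsilon 2^N v(z_1) + M \left( \frac{9 \rho^2}{\varepsilon d} \right)^N .
$$
With $\varepsilon = 2^{-N}/6$ this yields $\rho^N v(z_0) \leq d^N v(z_1) \leq 2M (9 \rho^2/ \varepsilon)^N$, as asserted.

Part (i) follows on taking for $v$ the modulus of the function. In (ii), every $v_n$ is $O(|z|^N)$ with the same $N$. But by the subharmonic form of the Denjoy-Carleman-Ahlfors theorem \cite[Chapter 8]{Hay}, among any $k \geq 2$ of the $v_n$ there is one of order at least $k/2$.

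For (iii), observe that $\kappa = r$ and $y \geq 1/r$ on the arc of integration in (\ref{tsujim}). Hence $\log^+ |1/S| = O(\log r)$ on the whole arc for large $r$, including the part in any fixed disc. This gives $\mathfrak{T}(r,S) = \mathfrak{T}(r,1/S) + O(1) = O(\log r)$, and Lemma \ref{lemknown}(iii) applies.
\qed

\subsection{Levin-Ostrovskii products}\label{products}

The following is a slight variant of a construction from \cite{LeO}. Let $(a_n)$, $(b_n)$ be finite or infinite real sequences without finite limit points. Assume that the open intervals $I_n$ with endpoints $a_n \neq b_n$ do not meet $[-1,1]$ and cover no point more than twice. Then $\sum |1/a_n - 1/b_n| \leq 2 \int_{|t| > 1} t^{-2} \, dt$, and so
\begin{equation}\label{psi}
\psi (z) = \prod_n \frac{1 - z/a_n}{1 - z/b_n}
\end{equation}
converges to a real meromorphic function; an empty product is $1$. For $z \in H$ the argument of the $n$th factor is, up to sign, the angle subtended by $I_n$ at $z$. Thus $|\arg \psi| \leq 2 \pi$ on $H$, and $\psi$ and $1/\psi$ are moderate by Lemma \ref{lemmod1}.

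\section{First steps: the growth of the logarithmic derivative}

From now on $f$ is a real meromorphic function in the plane, with at least one pole and finitely many multiple poles, such that $f$ and $f''$ have finitely many non-real zeros and poles. Set
\begin{equation}\label{defs}
L = \frac{f'}{f}, \quad F(z) = z - \frac1{L(z)}, \quad \hbox{so that} \quad \frac{f''}{f} = L' + L^2 = F' L^2 .
\end{equation}
The fixpoints of $F$ in $\C$ are the zeros and poles of $f$. The multiplier is $1 - 1/m$ at a zero of multiplicity $m$, and $1 + 1/m$ at a pole of multiplicity $m$.

\begin{prop}\label{propgrowth}
The functions $L$ and $\log^+ |f'|$ are moderate, and one of the following holds.\\
(I) $f$ and its derivatives are moderate.\\
(II) For each $\delta \in (0, \pi/2)$, as $z \to \infty$ with $\delta \leq \arg z \leq \pi - \delta$,
$$
zL(z) \to \infty, \quad F'(z) \to 1, \quad \arg L(z) = O(1),
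$$
where $\arg L$ denotes a continuous branch.
\end{prop}

The rest of this section is devoted to the proof. By Lemma \ref{lemknown}, $F$ has finitely many asymptotic values in $\C \setminus \R$. It has finitely many critical values there, because its multiple points are zeros of $ff''$. Choose $\rho \geq 1$, with $f(\pm \rho) \neq 0, \infty$, such that the disc $|z| < \rho$ contains all these values, all non-real zeros and poles of $f$, and all multiple poles of $f$. Put $\Omega = \Omega_\rho$. The function $J(w) = w + \rho^2/w$ maps $\Omega$ conformally onto $H$.

In this section a \textit{component} will mean a component $C \subseteq H$ of $F^{-1}(\Omega)$. Since $\Omega$ is simply connected and free of critical and asymptotic values, $F : C \to \Omega$ is conformal, with inverse $\phi = \phi_C$ say. Let $\lambda (C)$ be the number $\lambda$ of Lemma \ref{lemjulia} for the map $\phi \circ J^{-1}$, so that $\phi (w)/w \to \lambda (C)$ as $w \to \infty$ non-tangentially. If $\lambda (C) > 0$ then Rouch\'e's theorem shows that
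\begin{equation}\label{wide}
z \in C \quad \hbox{and} \quad F(z) \sim \frac{z}{\lambda (C)} \quad \hbox{for large $z$ in each sector $\delta \leq \arg z \leq \pi - \delta$.}
\end{equation}
In particular, $\lambda (C) > 0$ for at most one component.

\begin{lem}\label{lemsix}
The points $z \in \Omega_{2 \rho}$ at which $|yL(z)| > 6$ lie in the union of finitely many components.
\end{lem}
\textit{Proof.} Such a point satisfies $|F(z) - z| < y/6$. Hence $F(z) \in \Delta_z \subseteq \Omega$, and $z$ lies in a component $C$. By the local normal form of $F$, only finitely many components meet the disc $|z| \leq \rho$. It is therefore enough to obtain a contradiction when $C \subseteq \Omega$ and $\lambda (C) = 0$.

In this case $\Phi = J \circ \phi \circ J^{-1}$ maps $H$ into itself, has $\lambda = 0$, and has no fixpoint, because $F$ has none in $\Omega$. Let $\tau$ and $\mu$ be as in Lemma \ref{lemjulia}(iii), and let $p \in \partial \Omega$ satisfy $J(p) = \tau$. By continuity $F(p) = p$, so $p$ is a zero or pole of $f$. The choice of $\rho$ shows that $p$ is real with $|p| > \rho$. Thus $J'(p) \neq 0$ and $F'(p) = 1/\mu \geq 1$. This makes $p$ a pole of $f$, necessarily simple, and so $\mu = 1/2$.

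The positive harmonic function $P = \im J / |J - \tau|^2$ on $\Omega$ now satisfies $P(z) \geq 2 P(F(z))$. But Harnack's inequality on $\Delta_z$ gives $P(F(z)) > P(z)/2$, since $|F(z) - z| < y/6$.
\qed

If $yL$ is bounded on some $\Omega_r$, then Lemma \ref{lemmod1} gives (I) and the proposition is proved. Assume the contrary. By Lemma \ref{lemsix}, some component $C$ contains a sequence $z_n = x_n + i y_n \to \infty$ with $y_n L(z_n) \to \infty$. Then $F(z_n) = z_n + o(y_n)$, and so $w_n = J(F(z_n))$ satisfies $|w_n| \sim |z_n|$ and $\im w_n \sim y_n$. Lemma \ref{lemjulia}(ii) gives $\lambda (C) = 1$. Hence $C$ is the only component containing such a sequence, and $yL$ is bounded near infinity on $H \setminus C$.

\begin{lem}\label{lemchi}
The function $\chi (w) = \phi_C (w) - w$ has no zeros in $\Omega$, and has bounded argument on some $\Omega_r$.
\end{lem}
\textit{Proof.} A zero of $\chi$ would be a fixpoint of $F$ in $\Omega$. Since $\lambda (C) = 1$,
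\begin{equation}\label{imchi}
- \im \chi (w) \leq \im w - \im J(w) = \frac{\rho^2 \im w}{|w|^2} \quad (w \in \Omega).
\end{equation}
Use Lemma \ref{lemknown}(ii) to choose $r > \rho$ such that neither of $\pm r$ is a fixpoint of $F$ or a limit of $F$ along a path tending to infinity in $H$. At each end of the semicircle $\{ w \in H : |w| = r \}$ the function $\phi_C$ has a limit on the sphere, since its cluster set is connected and countable. By the choice of $r$ this limit is finite, and the corresponding limit of $\chi$ is not $0$. Hence a continuous branch $\alpha$ of $\arg \chi$ on $\Omega$ is bounded on the semicircle.

Suppose that $\alpha$ is unbounded on $\Omega_r$. Then there is an integer $k$ such that
$$
X = \{ w \in \Omega_r : (2k-1) \pi < \alpha (w) < 2k \pi \}
$$
is non-empty and has no boundary point on the semicircle. The function $- \im \chi$ is positive and harmonic on $X$ and vanishes on $\partial X \cap H$. By (\ref{imchi}) it also tends to $0$ at real boundary points and at infinity. This contradicts the maximum principle.
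\qed

Now $L = 1/(\chi \circ F)$ on $C$, and $1/\chi$ is moderate by Lemmas \ref{lemmod1} and \ref{lemchi}. For large $z \in C$, either $|L(z)| \leq 2/y$, or $F(z) \in \Delta_z$ and so $\kappa (F(z)) \leq 5 \kappa (z)$. It follows that $L$ is moderate. So is $\log^+ |f'| \leq \log^+ |f| + \log^+ |L|$, by Lemma \ref{lemmod1}(ii). Finally, (\ref{wide}) gives $F(z) \sim z$ in each sector. Thus $zL = (1 - F/z)^{-1} \to \infty$ there, $F' \to 1$ by Cauchy's estimate, and $\arg L$ is bounded by Lemma \ref{lemchi}. This is (II), and Proposition \ref{propgrowth} is proved.
\qed

\section{The curves on which $f'$ is real}

Set
\begin{equation}\label{gh}
g = f', \quad h(z) = f(z) - z f'(z), \quad \hbox{so that} \quad dh = - z \, dg .
\end{equation}

\begin{definition}
A vertex is a zero or pole of $f''$ in $\overline H$; it is exceptional if it is non-real or is a multiple pole of $f$. An edge is a component of $\{ z \in H : g(z) \in \R, \, g'(z) \neq 0 \}$. A face is a component of $\{ z \in H : g(z) \in \C \setminus \R \}$; it is univalent if $g$ maps it conformally onto $H$ or $-H$.
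\end{definition}

There are finitely many exceptional vertices, and the local normal form of $g$ gives the following facts. A bounded set meets finitely many edges and faces. The part in $H$ of the boundary of a face is a union of edges and non-real vertices. Each edge is mapped homeomorphically by $g$ onto an open interval, and each of its two ends tends to a vertex or to infinity. Exactly $m$ ends of edges tend to a real zero of $f''$ of multiplicity $m$, and the same is true of a real pole of $f$ of multiplicity $m$. In particular, \textit{just one end of one edge tends to a real simple pole of $f$}.

\begin{lem}\label{lemface}
Let $V$ be a face which contains no zero of $f''$.\\
(i) If $V$ is not univalent, then there exist a disc $\Delta$, a point $\beta \in \partial \Delta \setminus \R$ and a branch $\phi : \Delta \to V$ of $g^{-1}$ with $\phi (w) \to \infty$ as $w \to \beta$. In particular, $g \to \beta$ on a path tending to infinity in $V$.\\
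(ii) If $V$ is univalent, then the inverse $\phi : \pm H \to V$ of $g$ extends continuously to the closures on the sphere, and $\phi (g(z)) = z$ on $\overline V$. Hence $\partial V$ contains at most one pole of $f$, and if it contains one then $g$ is bounded near infinity on $\overline V$.
\end{lem}
\textit{Proof.} A branch of $g^{-1}$ on a disc or half-plane has a limit at every boundary point $\beta$ on the sphere, because the cluster set is a connected subset of $g^{-1}(\{ \beta \}) \cup \{ \infty \}$. This gives (ii).

For (i), take a local branch $\phi$ of $g^{-1}$ at $w_0 \in \pm H$, with values in $V$, and consider the discs in $\pm H$ with hyperbolic centre $w_0$. If $\phi$ extends to all of them then $V$ is univalent. Otherwise there is a largest disc $\Delta$ to which it extends, and a point $\beta \in \partial \Delta$ through which it cannot be continued. A finite limit of $\phi$ at $\beta$ would lie in $V$, where $g$ is locally univalent, and so the limit is $\infty$.
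\qed

The next lemma is the key to the method.

\begin{lem}\label{lemkey}
(i) No edge has both of its ends at real zeros of $f''$.\\
(ii) Let $V$ be a univalent face, with inverse map $\phi : \pm H \to V$, and let $\gamma \subseteq \partial V$ be an edge with $g(\gamma) \subseteq (a,b)$, where $a, b \in \R$. Then $\im h(\phi (a \pm it))$ and $\im h(\phi (b \pm it))$ cannot both tend to $0$ as $t \to 0+$.
\end{lem}
\textit{Proof.} On an edge, (\ref{gh}) gives $d (\im h) = - y \, dg$, so $\im h$ is strictly monotone. Since $h$ is real at a real zero of $f''$, this proves (i). In (ii), (\ref{gh}) gives
$$
\im h(\phi (a \pm it)) - \im h(\phi (b \pm it)) = \int_a^b \im \phi (s \pm it) \, ds .
$$
The integrand is positive, and for $s \in g(\gamma)$ it has a positive limit as $t \to 0+$. By Fatou's lemma the integral does not tend to $0$.
\qed

Call an edge \textit{short} if it joins a real zero of $f''$ to a real simple pole of $f$ and, together with the real segment between these points, bounds a univalent face. The open segment will be called its \textit{base}. A base contains no vertex, and so the bases of distinct short edges are disjoint.

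\begin{lem}\label{lemshort}
All but finitely many bounded edges are short. If there are no exceptional vertices then every bounded edge is short.
\end{lem}
\textit{Proof.} Discard the edges which end at an exceptional vertex, and those on the boundary of a bounded face whose closure contains an exceptional vertex. These are finite in number. Let $\gamma$ be any other bounded edge. Its ends are real and, by Lemma \ref{lemkey}(i), one of them is a simple pole $p$. The ends are therefore distinct, and $\gamma$ and the segment between them enclose a bounded Jordan domain $U$.

Let $V \subseteq U$ be the face adjacent to $\gamma$. By Lemma \ref{lemface}, $V$ is univalent and $p$ is the only pole on $\partial V$. Every edge on $\partial V$ has real ends, so it ends at $p$ by Lemma \ref{lemkey}(i), and so it is $\gamma$. Thus $V = U$, and the other end of $\gamma$ is a zero of $f''$.
\qed

Call an edge \textit{long} if it joins a real vertex, its \textit{foot}, to infinity. Long edges are disjoint crosscuts of $H$ and so are ordered from left to right. Two long edges with feet at zeros of $f''$ are \textit{neighbours} if no other such edge lies between them.

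\begin{lem}\label{lemlong}
Let $\gamma$, $\gamma'$ be neighbours, with feet $\xi \leq \xi'$, and let $U \subseteq H$ be the domain between them. Assume that $\overline U$ contains no exceptional vertex and that $g$ is bounded near infinity on $U$. Then $(\xi, \xi')$ contains a pole of $f$ which is the foot of a long edge.
\end{lem}
\textit{Proof.} Being monotone and bounded, $g$ has finite real limits at infinity along $\gamma$ and $\gamma'$. By Lindel\"of's theorem \cite[Chapter III]{Nev} these have a common value $\beta$, and $g(z) \to \beta$ uniformly as $z \to \infty$ in $U$. Hence every face in $U$ is univalent, by Lemma \ref{lemface}(i). Also, no edge in $U$ has both ends at infinity, since the maximum principle would make $\im g$ vanish on the subdomain of $U$ which it encloses.

Suppose that the conclusion fails. Then all edges in $U$ have both ends in $[\xi, \xi']$, so they are bounded and finite in number. Consequently a single face $V \subseteq U$ has both $\gamma$ and $\gamma'$ on its boundary. By Lemma \ref{lemface}(ii) the intervals $g(\gamma)$ and $g(\gamma')$ are disjoint. As they share the endpoint $\beta$, they lie between $g(\xi)$ and $g(\xi')$. But the inverse map of $V$ takes these two values to $\xi$ and $\xi'$, where $h$ is real. This contradicts Lemma \ref{lemkey}(ii).
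\qed

\section{The case where $f$ has finitely many poles}

This section proves the necessity in Theorem \ref{thm3}. Assume that $f$ has finitely many poles, and that all zeros and poles of $f$ and $f''$ are real.

\begin{lem}\label{lemfinite}
Let $\phi : \Delta \to H$ be a branch of $g^{-1}$ on a disc $\Delta$, and suppose that $\phi (w) \to \infty$ as $w \to \beta \in \partial \Delta$. Then $\beta$ is real, and $\im h(\phi (w)) \to 0$ as $w \to \beta$ along the radius.
\end{lem}
\textit{Proof.} If $f$ is rational then $f(z) = \beta z + E + O(1/|z|)$ at infinity, with $\beta$ and $E$ real, and $h(\infty) = E$. Assume then that $f$ is transcendental. By Lemma \ref{lemmod2}(i), alternative (II) of Proposition \ref{propgrowth} holds.

Let $b_n$ be the distinct zeros of $f$ of large modulus. Rolle's theorem gives a zero $a_n$ of $L$ between $b_n$ and the next zero of $f$ towards the origin. With $\psi$ as in (\ref{psi}), the function $L/\psi$ is moderate and has finitely many poles, and so is rational. Thus $zL$ has bounded argument on some $\Omega_r$. For small $\varepsilon > 0$ the function $1/(1 + (zL)^\varepsilon)$ is then bounded and analytic on $\Omega_r$, and it tends to $0$ on the imaginary axis by (II). By Lindel\"of's theorem it has no other limit along a path to infinity. Therefore $zL$ cannot tend to $0$ or $1$ along a path tending to infinity in $H$.

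Let $w$ lie on the radius to $\beta$, with $t = |w - \beta|$ small, and let $z = \phi (w)$. If $y \leq |z|/4$ then Schwarz' lemma gives $t |\phi'(w)| \leq 2y \leq |z|/2$. If $y > |z|/4$ then (\ref{defs}), (II) and the inequality $t \leq |w|$ give
$$
\frac{t |\phi'(w)|}{|z|} \leq \left| \frac{g(z)}{z g'(z)} \right| = \frac1{|z L(z) F'(z)|} \leq \frac12 .
$$
Integration yields $z = O(t^{-1/2})$. Hence $z(g(z) - \beta) \to 0$ as $t \to 0$, and by (\ref{gh}) $h(z)$ has a finite limit $E$. Now $zL = zg/(zg + h)$ tends to $1$ if $\beta \neq 0$, and to $0$ if $\beta = 0 \neq E$. Both are impossible, so $\beta = E = 0$.
\qed

By Lemmas \ref{lemface}(i) and \ref{lemfinite}, every face is univalent. Let $p$ be a pole of $f$, of multiplicity $m$, let $V$ be a face with $p \in \partial V$ and inverse map $\phi$, and let $\gamma \subseteq \partial V$ be an edge. Suppose that $g(\gamma)$ is a bounded interval $(a,b)$. Each of $\phi (a)$, $\phi (b)$ is a real zero of $f''$ or is $\infty$. By continuity in the first case, and Lemma \ref{lemfinite} in the second, both quantities in Lemma \ref{lemkey}(ii) tend to $0$, which is impossible. Thus $g(\gamma)$ is unbounded and $\gamma$ ends at $\phi (\infty) = p$.

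It follows that the face on the other side of $\gamma$ also has $p$ on its boundary. Since $H$ is connected and contains no vertices, every face has $p$ on its boundary, and there are at most $m+1$ faces. By symmetry, $g$ takes each non-real value at most $m+1$ times in $\C$. Hence $g$ is rational of degree at most $m+1$, and $p$ is its only pole on the sphere. This means that $f$ has no pole in $\C$ other than $p$, and is $O(|z|)$ at infinity. Thus $f$ has the form (\ref{ratform}) with $Q$ real of degree $m+1$, and the zeros of $Q$ are real because those of $f$ are. Theorem \ref{thm3} is proved.
\qed

\section{The case where $f$ has infinitely many poles}

In view of Lemma \ref{lemform}, all that remains of Theorem \ref{thm2} is to show that (i) implies (ii). Assume that $f$ has infinitely many poles. Note that the hypotheses, and the alternatives (I) and (II), are unchanged if $f(z)$ is replaced by $f(-z)$.

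\begin{prop}\label{propmatch}
Suppose that $f$ has infinitely many positive poles, or that (I) holds. Then there is a product $\psi_+$ as in Section \ref{products} whose zeros are all but finitely many of the positive zeros of $f''$, with the same multiplicities, and whose poles are simple and lie at positive poles of $f$.
\end{prop}

The main step in the proof is the following lemma.

\begin{lem}\label{lembounded}
Under the hypotheses of Proposition \ref{propmatch}, suppose that infinitely many long edges have their feet at positive zeros of $f''$. Label them $\gamma_1, \gamma_2, \ldots$ from left to right, with feet $\xi_1 \leq \xi_2 \leq \ldots$, and let $U_j$ be the domain between $\gamma_j$ and $\gamma_{j+1}$. Then for all large $j$ the set $\overline{U_j}$ contains no exceptional vertex and $g$ is bounded near infinity on $U_j$.
\end{lem}
\textit{Proof.} The first assertion holds because $\xi_j \to + \infty$ and the $U_j$ are disjoint. Only large $j$ will be considered. If $f$ has finitely many positive poles then (I) holds, and the functions equal to $|\im g|$ on $U_j$ and to $0$ elsewhere are subharmonic and contradict Lemma \ref{lemmod2}(ii). Hence there are infinitely many $j$ for which $(\xi_j, \xi_{j+1})$ contains a pole $p$.

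For each such $j$ there is a path tending to infinity in $\overline{U_j} \cap H$ on which $g$ is bounded. To see this, assume the contrary. Let $\gamma$ be the edge ending at $p$, and let $V, V' \subseteq U_j$ be the faces on its two sides. They are univalent by Lemma \ref{lemface}(i). By Lemma \ref{lemface}(ii), $p$ is the only pole on their boundaries, and $g$ is bounded near infinity on their closures. Hence every edge on $\partial V \cup \partial V'$ is bounded, so it ends at $p$ by Lemma \ref{lemkey}(i), and so it is $\gamma$. This makes $V \cup V' \cup \gamma \subseteq U_j$ both open and closed in $H$, which is absurd.

The path can be taken to be simple, and extended to start at a point of $(\xi_j, \xi_{j+1})$ which is not a pole. Doing this for an increasing sequence of indices $j$, no two of them consecutive, gives disjoint crosscuts $\sigma_1, \sigma_2, \ldots$ of $H$, on each of which $g$ is bounded. Let $D_n$ be the domain between $\sigma_n$ and $\sigma_{n+1}$.

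Suppose that $g$ is not bounded near infinity on $D_n$. Choose $r_n$ so large that $g$ has no poles in $\overline{D_n} \cap \{ |z| \geq r_n \}$, and then $M_n > 1$ such that $|g| < M_n$ on the boundary of $D_n' = D_n \cap \{ |z| > r_n \}$. The function $v_n$ equal to $\log^+ |g/M_n|$ on $D_n'$ and to $0$ elsewhere is continuous, subharmonic and non-constant, and $v_n \leq \log^+ |g|$. By Proposition \ref{propgrowth} and Lemma \ref{lemmod2}(ii), this occurs for only finitely many $n$. For large $j$ the domain $U_j$ lies in $\overline{D_n} \cup \overline{D_{n+1}}$ for some large $n$, and the lemma follows.
\qed

\noindent
\textit{Proof of Proposition \ref{propmatch}.} By Lemma \ref{lemshort}, every edge ending at a large positive zero $a$ of $f''$ is short or long, and the number of these edges is the multiplicity of $a$. Assign to each such edge a pole $b$ of $f$ as follows. If the edge is short, let $b$ be its other end. Long edges need only be considered if there are infinitely many. In that case the edge is one of the $\gamma_j$, with $j$ large, and Lemmas \ref{lemlong} and \ref{lembounded} supply a pole $b \in (\xi_j, \xi_{j+1})$ which is the foot of a long edge.

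Distinct edges receive distinct poles, because only one edge ends at a simple pole. The open intervals with endpoints $a, b$ which arise from short edges are pairwise disjoint, and so are those which arise from long edges. After finitely many are omitted they all lie in $(1, + \infty)$. The corresponding product (\ref{psi}) has the required properties.
\qed

\begin{lem}\label{lemnotII}
Alternative (I) of Proposition \ref{propgrowth} holds.
\end{lem}
\textit{Proof.} Suppose that (II) holds. It may be assumed that $f$ has infinitely many positive poles. Set
$$
S = \frac{\psi_+ f}{f''} = \frac{\psi_+}{F' L^2}, \quad \Sigma = \{ z : |z| > r_0, \, |\arg z| < \pi/4 \} ,
$$
where $r_0$ is large and $S \neq 0$ on $|z| = r_0$. Since $f/f''$ has a double zero at each pole of $f$, the real meromorphic function $S$ is analytic on $\overline \Sigma$ and has infinitely many zeros in $\Sigma$. By (II) and Section \ref{products}, $S$ has bounded argument on $\partial \Sigma$, and $|S(z)| < |z|^N$ there for some $N \in \N$.

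Let $v = \log^+ |z^{-N} S|$ on $\Sigma$, and $v = 0$ elsewhere. Then $v$ is subharmonic, so its mean on $|z| = t$ is non-decreasing, and this mean is at most $m(t,S)$. Since $1/S = (L' + L^2)/\psi_+$ is moderate, (\ref{LO}) holds by Lemma \ref{lemmod2}(iii). The means are therefore $O(t \log t)$, and Poisson's formula gives $v(z) = O(|z| \log |z|)$. As $\Sigma$ has opening $\pi/2$, the Phragm\'en-Lindel\"of principle yields $v \equiv 0$. Thus
$$
I(t) = \int_{- \pi/4}^{\pi/4} \log |S(t e^{i \theta})| \, d \theta \leq \frac{N \pi}{2} \log t \quad (t \geq r_0).
$$
Let $n(t)$ be the number of zeros of $S$ in $\Sigma \cap \{ |z| < t \}$. Because $\arg S$ is bounded on $\partial \Sigma$, the argument principle gives $2 \pi n(t) = t I'(t) + O(1)$ whenever $S$ has no zero on $|z| = t$. Since $I$ is continuous, it follows that $\int_{r_0}^r n(t) t^{-1} \, dt = O(\log r)$. Hence $n(t)$ is bounded, which is a contradiction.
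\qed

Proposition \ref{propmatch} now applies to both $f(z)$ and $f(-z)$, and gives products $\psi_+$ and $\psi_-$ for the positive and negative zeros of $f''$. Choose a real rational function $R_1 \not\equiv 0$ such that
$$
S = \frac{R_1 \psi_+ \psi_-}{f''}
$$
is a real entire function with only real zeros. At a simple pole of $f$ the function $f''$ has a triple pole, and so \textit{$S$ has a zero of multiplicity at least $2$ at all but finitely many poles of $f$}. Both $Sf''$ and $1/S$ are moderate, the latter by (I). Lemma \ref{lemmod2}(iii) and the monotonicity of $T(r,S) = m(r,S)$ show that $S$ has order at most $1$.

\begin{lem}\label{lemlinear}
There exist a real polynomial $P$ such that $S_1 = S/P$ is entire, and a polynomial $\ell$ of degree at most $1$, such that $(f - \ell) S_1$ is moderate.
\end{lem}
\textit{Proof.} Suppose that $|S f''| \leq M \kappa^N$ on $\Omega_r$, where $r$ is large. Let $P$ be a monic polynomial of degree $N+3$ formed from zeros of $S$. Then $S_1$ is real entire, of order at most $1$, with real zeros, and so Hadamard's factorisation shows that $|S_1(x+iy)|$ is a non-decreasing function of $y > 0$. For $z \in \Omega_r$ and $t \geq 0$,
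$$
|P(z+it)| \geq (y+t)^{N+3}, \quad \kappa (z+it) \leq \left( \frac{|z|}{y} \right)^2 (y+t) ,
$$
and hence
$$
|S_1(z) f''(z+it)| \leq \frac{|S(z+it) f''(z+it)|}{|P(z+it)|} \leq M \left( \frac{|z|}{y} \right)^{2N} \frac1{(y+t)^3} .
$$
It follows that
$$
u(z) = - \int_0^\infty t f''(z+it) \, dt
$$
is analytic on $\Omega_r$ and satisfies $|S_1 u| \leq M (|z|/y)^{2N} / (2y)$. Differentiating under the integral sign and integrating by parts twice gives $u'' = f''$. Thus $\ell = f - u$ is the required polynomial.
\qed

If $\ell = \widetilde \ell$ then $(f - \ell) S_1$ is real and moderate, with finitely many poles, and so is rational by Lemma \ref{lemmod2}(i). This is impossible, since it vanishes at infinitely many poles of $f$ but is not identically zero. Hence $\ell \neq \widetilde \ell$.

Next, the function
$$
W = (f - \ell)(f - \widetilde \ell) S_1 \not\equiv 0
$$
is real, has finitely many poles, and is moderate by (I) and Lemma \ref{lemlinear}. It is therefore rational. Consequently $f - \ell$ and $f - \widetilde \ell$ have finitely many zeros, and $2T(r,f) \leq T(r,S_1) + O(\log r)$, so that $f$ has order at most $1$. The transcendental function
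\begin{equation}\label{Theta}
\Theta = \frac{f - \ell}{f - \widetilde \ell}
\end{equation}
thus has order at most $1$, finitely many zeros and poles, and modulus $1$ on $\R$. Hence $\Theta (z) = R(z) e^{icz}$, with $c \in \R \setminus \{ 0 \}$ and $R$ a rational function of modulus $1$ on $\R$. Interchanging $\ell$ and $\widetilde \ell$ if necessary makes $c > 0$. Writing $\ell = A - iB$ with real polynomials $A$, $B$, and solving (\ref{Theta}) for $f$, gives (\ref{form}). Theorem \ref{thm2} is proved.
\qed

\section{Completion of the proof of Theorem \ref{thm1}}

Let $f$ satisfy the hypotheses of Theorem \ref{thm1}. By Theorem \ref{thm3} it has infinitely many poles, and by Theorem \ref{thm2} it has the form (\ref{form}). Use the notation of Section \ref{formsection}, and let $d \in \{ 0, 1 \}$ be the degree of $B$. There are no exceptional vertices, and so every bounded edge is short. It will be shown that $f - \ell$ has no zeros, by counting the zeros of $f''$ in two ways.

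\begin{lem}\label{lemedges}
(i) If $d = 1$ there are no long edges. If $d = 0$ then Lemma \ref{lemlong} applies to every pair of neighbours.\\
(ii) For all but finitely many short edges, $B' f'' > 0$ on the base.
\end{lem}
\textit{Proof.} By Lemma \ref{lemform}, if $r$ is large then $g - \ell'$ has no zeros in $\overline{\Omega_r}$, and a continuous branch of its argument on $\Omega_r$ is $cx + O(1)$. On an edge, the values of $g - \ell'$ lie on a fixed horizontal line. Hence this argument is bounded on the tail of a long edge, and so $x$ is bounded on that edge. But (\ref{f1asym}) shows that $g \to \ell'$ as $z \to \infty$ in $H$ with $x$ bounded. Thus a long edge can exist only if $\ell'$ is real, that is, $d = 0$. Moreover, the domain between two neighbours lies in a vertical half-strip, where $g$ is bounded near infinity. This proves (i).

For all but finitely many short edges, the enclosed face $V$ lies in $\Omega_r$. Then $g(\overline V)$ contains the closure of $H$ or of $-H$, but not $\ell'$. It follows that $\im \ell' = - B'$ is non-zero and that $\im g$ has the sign of $B'$ on $V$. So does $g' = f''$ on the base, which proves (ii).
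\qed

Write $R(\infty) = e^{2i \theta_0}$ with $\theta_0 \in \R$, and let $K_0(z) = \cot (cz/2 + \theta_0)$. Choose real $s_1 < 0 < s_2$, both of large modulus, with $K_0(s_1) = 1$ and $K_0(s_2) = -1$. Let $\Gamma$ be the boundary of the square which is symmetric about $\R$ and has vertical sides through $s_1$ and $s_2$. The function $R(\infty) e^{icz}$ is purely imaginary on the vertical sides, small on the top side and large on the bottom side. Hence, as $s_1 \to - \infty$ and $s_2 \to + \infty$,
\begin{equation}\label{KK0}
|K_0| = 1 + o(1), \quad K - q = (1 + o(1)) K_0 \quad \hbox{uniformly on $\Gamma$.}
\end{equation}
Let $Z$ be the number of zeros of $f''$ in $(s_1, s_2)$, and $N$ the number of poles of $f$ there. Let $\nu$ be the number of zeros of $f - \ell$ in $\C$, which is finite by (\ref{f0}). All zeros are counted with multiplicity.

First, (\ref{f0}), (\ref{f2}) and (\ref{KK0}) give
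$$
\frac{f''}{(f - \ell)(f - \widetilde \ell)} = \frac{2 \omega^2 (K-q)}{B} = \left( \frac{c^2}{2} + o(1) \right) \frac{K_0}{B} \quad \hbox{on $\Gamma$.}
$$
Since $f''$ has only real zeros and poles, the number of zeros minus the number of poles of the left-hand side inside $\Gamma$ is $(Z - 3N) - 2(\nu - N)$. For $K_0/B$ this number is $1 - d$. The argument principle therefore yields
\begin{equation}\label{count1}
Z = N + 1 - d + 2 \nu .
\end{equation}

Second, $Z$ is the number of edges which end at zeros of $f''$ in $(s_1, s_2)$. By (\ref{f2}) and (\ref{KK0}), $f''(s_1)$ has the sign of $B(s_1)$, and $f''(s_2)$ has the sign of $-B(s_2)$. Thus $B' f'' \leq 0$ at $s_1$ and $s_2$, and by Lemma \ref{lemedges}(ii) neither point lies on the base of a short edge. Each short edge counted by $Z$ therefore ends at a pole in $(s_1, s_2)$. If $d = 1$ there are no other edges to count. If $d = 0$ and $k \geq 1$ of the $Z$ edges are long, then Lemmas \ref{lemlong} and \ref{lemedges}(i) give $k-1$ poles in $(s_1, s_2)$ which are feet of long edges. Since only one edge ends at each pole, in both cases
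\begin{equation}\label{count2}
Z \leq N + 1 - d .
\end{equation}

Comparing (\ref{count1}) and (\ref{count2}) gives $\nu = 0$. By (\ref{Theta}), $\Theta$ then has no zeros or poles, so $R$ is constant and
$$
f(z) = A(z) + B(z) \cot (cz/2 + \theta_0).
$$
If $d = 0$ this is conclusion (i). If $d = 1$, let $x_0$ be the zero of $B$. Since $f - \ell = B(K+i)$ does not vanish at $x_0$, the function $K$ has a pole there. Thus $K(z) = \cot (c(z - x_0)/2)$, which gives conclusion (ii). In this case $f'$ has infinitely many non-real zeros by Lemma \ref{lemform}. The proof of Theorem \ref{thm1}, and with it that of Conjecture \ref{conhsw}, is complete.
\qed

\end{document}
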